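\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\df}{\operatorname{d}}
\newcommand{\dt}{\operatorname{d}_{\otimes}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ad}{\operatorname{Ad}}
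\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[W$^*$-superrigidity of diffeomorphism groups]{W$^*$-superrigidity of diffeomorphism groups\\ and other complete transformation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the diffeomorphism group and the homeomorphism group of a closed manifold, viewed as discrete groups, are W$^*$-superrigid. In particular, the II$_1$ factor $L(\Diff^\infty(X))$ is a complete invariant of the smooth manifold $X$. Superrigidity also holds for groups of Hamiltonian diffeomorphisms, for $\Aut([0,1],\mathrm{Leb})$, for full groups of ergodic equivalence relations and for $\Sym(\N)$. All these factors have trivial fundamental group.
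\end{abstract}

\maketitle

\section{Introduction}

How much of a group $G$ is retained by its von Neumann algebra $LG$? The question goes back to Murray and von Neumann. A group with infinite conjugacy classes (icc) is called \emph{W$^*$-superrigid} if everything is retained, in the sense that every isomorphism between $LG$ and another group factor $L\Lambda$ comes from an isomorphism $G\cong\Lambda$.

For countable groups, both extremes occur. All amenable icc groups give the same factor \cite{Co76}. The free group factors have recently been shown to be isomorphic \cite{OAI26a}, and even property (T) does not imply W$^*$-superrigidity \cite{Zh26}. On the other hand, W$^*$-superrigid groups were discovered in \cite{IPV10}, and examples with property (T) in \cite{CIOS21}. There are now strong rigidity theorems for property (T) lattices \cite{OAI26b} and for mapping class groups \cite{MCG26}.

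Boutonnet, Drimbe, Ioana and Popa \cite{BDIP23} found that non-separability can itself be a source of rigidity. Their theorem implies, for instance, that the factor of the discrete group $\R*\cdots*\R$ remembers the number of terms. This factor does not remember the group, because $L\R\cong LH$ for every abelian group $H$ of cardinality $2^{\aleph_0}$. We show that, for the classical transformation groups of geometry and ergodic theory, the factor remembers the whole group.

\begin{thm}\label{main}
Let $G$ be one of the following groups, endowed with the discrete topology.
\begin{enumerate}[\rm(a)]
\item Any group with $\Diff^r_0(X)\subset G\subset\Diff^r(X)$, where $X$ is a closed connected manifold of positive dimension, $0\leq r\leq\infty$ and $r\neq\dim X+1$.
\item The group $\Ham(X,\omega)$ of Hamiltonian diffeomorphisms of a closed connected symplectic manifold of positive dimension.
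\item The group $\Aut(X,\mu)$ of a standard non-atomic probability space, or the full group $[\cR]$ of a countable ergodic measure preserving equivalence relation on $(X,\mu)$.
\item The group $\Sym(\N)$ of all permutations of $\N$.
\end{enumerate}
Then $LG$ is a II$_1$ factor. Let $\Lambda$ be any icc group, $p\in L\Lambda$ a projection and $\theta:LG\rightarrow pL\Lambda p$ a $*$-isomorphism. Then $p=1$, and there exist a group isomorphism $\delta:G\rightarrow\Lambda$, a character $\chi:G\rightarrow\T$ and a unitary $w\in L\Lambda$ such that
\[\theta(u_g)=\chi(g)\,w^*v_{\delta(g)}w,\quad\text{for every }g\in G.\]
\end{thm}

Here $u_g$ and $v_\lambda$ are the canonical unitaries, and $\Diff_0^r(X)$ is the identity component of $\Diff^r(X)$. For $r=0$ we mean $\Homeo(X)$, and $X$ need only be a topological manifold. Any group $\Lambda$ with $L\Lambda\cong LG$ is automatically icc, so the theorem applies to it. From now on, ``W$^*$-superrigid'' refers to the full conclusion of Theorem \ref{main}, including the statement about corners.

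\begin{cor}\label{maincor}
Let $X,Y$ be closed connected manifolds of positive dimension, and $\cR,\mathcal S$ equivalence relations as in {\rm(c)}.
\begin{enumerate}[\rm(1)]
\item If $X,Y$ are smooth, then $L(\Diff^\infty(X))\cong L(\Diff^\infty(Y))$ if and only if $X$ and $Y$ are diffeomorphic.
\item $L(\Homeo(X))\cong L(\Homeo(Y))$ if and only if $X$ and $Y$ are homeomorphic.
\item $L([\cR])\cong L([\mathcal S])$ if and only if $\cR\cong\mathcal S$.
\item For every $G$ in Theorem \ref{main}, the fundamental group $\mathcal F(LG)$ is trivial and $\Out(LG)\cong\Hom(G,\T)\rtimes\Out(G)$. In particular, every automorphism of $L(\Sym(\N))$ is inner.
\end{enumerate}
\end{cor}

Thus group factors distinguish exotic spheres. Part (3) contrasts with the behaviour of the usual separable factor of $\cR$, which does not determine $\cR$ in general \cite{CJ82}.

The proof uses no deformation, property (T) or spectral gap. Their role is played by the completeness of a Polish topology on $G$, although $\theta$ is not assumed to respect this topology in any way. Each single unitary $\theta(u_g)$ is close to a finite linear combination of the $v_\lambda$, and the goal is to bound the number of terms independently of $g$. Because $G$ contains infinite products of elements with disjoint supports, a diagonal argument gives such a bound near the identity in a subgroup with small support. At first this holds for only one fixed accuracy. A zero-one law (Lemma \ref{zeroone}) improves it to every accuracy, and Baire's theorem then spreads it to a neighborhood of the identity in $G$. Our main technical result, Theorem \ref{local}, passes from this neighborhood to all of $G$. We conclude with the height criterion of Ioana, Popa and Vaes \cite{IPV10}, in the form due to Krogager and Vaes \cite{KV15}.

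That criterion is the closest earlier result, and the representation $\Pi$ of Subsection \ref{threefold} is taken from its proof. The diagonal argument is of a kind familiar from work on the small index property, the Bergman property and automatic continuity \cite{DNT86,Be06,RS07,Ma16,LM18}. The averaging in Lemma \ref{continuous} is in the spirit of de Leeuw and Glicksberg \cite{dLG65}.

Section \ref{defect} introduces the defect of a subset of $G$, which measures the failure of a uniform bound, and establishes its properties. In Section \ref{results} we prove a superrigidity criterion for Polish groups (Theorem \ref{criterion}) and derive Theorem \ref{main} from it. Section \ref{remarks} discusses the limits of the method.

\section{The defect of a set of group elements}\label{defect}

Throughout this section, $G$ is a non-trivial icc Polish group and $LG$ is the von Neumann algebra of the underlying discrete group. We fix an icc group $\Lambda$, put $N=L\Lambda$, and fix an identification
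\[M:=LG=pNp,\]
for some projection $p\in N$. All $2$-norms are computed with the trace $\tau$ of $N$ and its tensor powers. Since $M$ is a factor, the $u_g$ form an orthogonal basis of $L^2(M)$, with $\|u_g\|_2=\|p\|_2$. We write $\widehat x(\lambda)=\tau(xv_\lambda^*)$ for $x\in N$, we denote by $(N)_1$ the operator norm unit ball, and we put $\T\Lambda=\{cv_\lambda\mid c\in\T,\lambda\in\Lambda\}$.

We also fix a countable dense subgroup $G_*<G$. Every $g\neq e$ has infinitely many conjugates under $G_*$: a finite $G_*$-class would be closed, and so would equal the $G$-class. Consequently,
\begin{equation}\label{wm}
\text{every finite dimensional $\Ad(G_*)$-invariant subspace of $L^2(M)$ lies in $\C p$.}
\end{equation}

\subsection{Height}
Following \cite{Io10,IPV10}, the \emph{height} of $x\in N$ is $h(x)=\max_{\lambda}|\widehat x(\lambda)|$. In the next statement, $\prec$ denotes Popa's intertwining relation.

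\begin{thm}[{\cite[Theorem 4.1]{KV15}}]\label{KV}
Let $\Gamma$ be a countable group, $q\in L\Gamma$ a nonzero projection and $\mathcal G<\mathcal U(qL\Gamma q)$ a subgroup. Assume that:
\begin{enumerate}[\rm(1)]
\item the conjugation representation of $\mathcal G$ on $L^2(qL\Gamma q)\ominus\C q$ has no nonzero finite dimensional subrepresentation;
\item $\mathcal G''\nprec L(C_\Gamma(\gamma))$, for every $\gamma\in\Gamma\setminus\{e\}$;
\item the heights of the elements of $\mathcal G$, relative to $\Gamma$, are bounded away from $0$.
\end{enumerate}
Then $q=1$ and $w\mathcal Gw^*\subset\T\Gamma$, for some unitary $w\in L\Gamma$.
\end{thm}

We extend this to our uncountable setting by gluing, using the following uniqueness statement.

\begin{lem}\label{unique}
Assume that $p=1$. Let $w,w'\in\mathcal U(N)$ be such that $wu_gw^*\in\T\Lambda$ and $w'u_gw'^*\in\T\Lambda$, for every $g\in G_*$. Then $w'w^*\in\T\Lambda$.
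\end{lem}

\begin{proof}
Write $wu_gw^*\in\T v_{\delta(g)}$ and $w'u_gw'^*\in\T v_{\delta'(g)}$, and put $y=w'w^*$. Then $yv_{\delta(g)}\in\T v_{\delta'(g)}y$. So for every $c>0$, the finite set $F=\{\lambda\mid|\widehat y(\lambda)|\geq c\}$ satisfies $\delta'(g)F\delta(g)^{-1}=F$. Hence $F^{-1}F$ is invariant under conjugation by $\delta(G_*)$. Applying \eqref{wm} to the span of $\{w^*v_\lambda w\mid\lambda\in F^{-1}F\}$ gives $|F|\leq1$. As $c$ is arbitrary, $y\in\T\Lambda$.
\end{proof}

\begin{prop}\label{height}
Assume that $\inf_{g\in G}h(u_g)>0$. Then $p=1$ and there exist an isomorphism $\delta:G\rightarrow\Lambda$, a character $\chi$ of $G$ and $w\in\mathcal U(N)$ with $wu_gw^*=\chi(g)v_{\delta(g)}$, for every $g\in G$.
\end{prop}

\begin{proof}
Let $k\in G$. We first find a countable subgroup $G_1<G$ containing $G_*$ and $k$, and a countable icc subgroup $\Lambda_1<\Lambda$, such that $p\in L\Lambda_1$ and $LG_1=pL\Lambda_1p$. Start with $\langle G_*,k\rangle$ and the trivial subgroup of $\Lambda$, and repeat the following operations countably many times.
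\begin{itemize}
\item Add to the subgroup of $\Lambda$ the Fourier supports of the $u_g$, for all $g$ obtained so far.
\item Add to it countably many elements witnessing that its non-trivial elements have infinite conjugacy classes.
\item Add to the subgroup of $G$ the Fourier supports, relative to $G$, of the elements $pv_\lambda p$, for all $\lambda$ obtained so far.
\end{itemize}
The unions $G_1$ and $\Lambda_1$ are as required.

Theorem \ref{KV} applies to $\{u_g\}_{g\in G_1}\subset pL\Lambda_1p$. Indeed, (1) follows from \eqref{wm}. Condition (2) holds because $LG_1$ is a corner of $L\Lambda_1$, and centralizers of non-trivial elements have infinite index in $\Lambda_1$. Thus $p=1$, and there is a unitary $w_k$ which conjugates $u_k$ and all $u_g$, $g\in G_*$, into $\T\Lambda$.

Put $w=w_e$. Lemma \ref{unique} gives $w_kw^*\in\T\Lambda$, so $wu_kw^*\in\T\Lambda$ for every $k\in G$. Write $wu_kw^*=\chi(k)v_{\delta(k)}$. Then $\chi$ and $\delta$ are homomorphisms, and $\delta$ is bijective because the $u_k$ form an orthonormal basis of $L^2(N)$.
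\end{proof}

\subsection{The defect}
Let $\cP_n\subset N$ be the set of linear combinations of at most $n$ of the unitaries $v_\lambda$.

\begin{defn}
The \emph{defect} of a bounded set $\cX\subset N$ is
\[\df(\cX)=\inf_{n\geq1}\ \sup_{x\in\cX}\ \dist_{\|\cdot\|_2}(x,\cP_n).\]
For $Y\subset G$ and $x\in N$, we write $Yx=\{u_gx\mid g\in Y\}$ and $\df(Y)=\df(\{u_g\mid g\in Y\})$.
\end{defn}

The defect is monotone and vanishes on finite sets. It satisfies $\df(\cX^*)=\df(\cX)$, $\df(c\cX)=|c|\df(\cX)$ and $\df(\cX+\cY)\leq\df(\cX)+\df(\cY)$.

\begin{lem}\label{subadditive}
The following hold.
\begin{enumerate}[\rm(1)]
\item If $\cX,\cY\subset(N)_1$, then $\df(\cX\cY)\leq\df(\cX)+\df(\cY)$.
\item If $Y\subset G$ and $\df(Y)<\|p\|_2$, then $\inf_{g\in Y}h(u_g)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\alpha>\df(\cX)$, $\beta>\df(\cY)$ and $\varepsilon>0$. Choose $n$ such that all $x\in\cX$ and $y\in\cY$ admit $a,b\in\cP_n$ with $\|x-a\|_2\leq\alpha$ and $\|y-b\|_2\leq\beta$. We may take $a$ to be the sum of the $n$ largest Fourier terms of $x$, so that $\|a\|\leq n$.

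Put $f(t)=\min(1,t^{-1/2})$ and $a'=af(a^*a)\in(N)_1$. If $a=v|a|$ is the polar decomposition, then $a-a'=v(|a|-1)_+$. Since $\|x\|\leq1$, we have
\[\operatorname{Re}\langle x-a',a-a'\rangle=\operatorname{Re}\tau\big((|a|-1)_+(v^*x-1)\big)\leq0.\]
Therefore $\|x-a'\|_2\leq\|x-a\|_2\leq\alpha$. Fix a polynomial $P$ with $|P-f|\leq\varepsilon/n$ on $[0,n^2]$, and put $a''=aP(a^*a)$. Then $\|a''-a'\|\leq\varepsilon$, whence
\[\|xy-a''b\|_2\leq\|(x-a'')y\|_2+\|a''(y-b)\|_2\leq\alpha+\varepsilon+(1+\varepsilon)\beta.\]
Since $a''b\in\cP_{n'}$, for some $n'$ which depends only on $n$ and $P$, (1) follows.

(2) If $\dist(u_g,\cP_n)\leq\alpha<\|p\|_2$, then $nh(u_g)^2\geq\|p\|_2^2-\alpha^2$.
\end{proof}

In particular, $\df(YY')\leq\df(Y)+\df(Y')$ and $\df(aYb)=\df(Y)$, for all $Y,Y'\subset G$ and $a,b\in G$. We use these facts without further mention.

\subsection{A zero-one law}

\begin{lem}\label{zeroone}
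Let $\cV$ be a downward directed family of subsets of $G$ which is invariant under conjugation by a subgroup $A<G$. Assume that every $g\neq e$ has infinitely many conjugates under $A$. If $\inf_{V\in\cV}\df(Vx)=0$ for some nonzero $x\in pN$, then $\inf_{V\in\cV}\df(V)=0$.
\end{lem}

\begin{proof}
Let $\mathcal J=\{x\in pN\mid\inf_{V\in\cV}\df(Vx)=0\}$. This is a linear subspace because $\cV$ is directed, and a right ideal of $N$ by Lemma \ref{subadditive}(1). It is $\|\cdot\|_2$-closed in $N$, since $|\df(Vx)-\df(Vx')|\leq\|x-x'\|_2$. Hence $\mathcal J=zN$, for a nonzero projection $z\leq p$.

For $a\in A$ we have $V(u_ax)=u_a\big((a^{-1}Va)x\big)$. By Lemma \ref{subadditive}(1), $u_a\mathcal J\subset\mathcal J$. Thus $z\in(LA)'\cap M$. This relative commutant is $\C p$ by our assumption on $A$. So $p=z\in\mathcal J$.
\end{proof}

\subsection{The threefold representation}\label{threefold}
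Let $\Delta:N\rightarrow N\ovt N$ be the comultiplication, given by $\Delta(v_\lambda)=v_\lambda\otimes v_\lambda$. Put $\widetilde N=N\ovt N\ovt N$ and
\[\pi_1(g)=\Delta(u_g)\otimes u_g,\qquad\pi_2(g)=u_g\otimes\Delta(u_g),\qquad q_i=\pi_i(e).\]
The formula $\Pi(g)\eta=\pi_1(g)\eta\pi_2(g)^*$ defines a unitary representation of the abstract group $G$ on $q_1L^2(\widetilde N)q_2$. The vector $\xi=q_1q_2$ satisfies
\begin{equation}\label{fourth}
\tau(\Pi(g)\xi)=\tau(\pi_1(g)\pi_2(g)^*)=\sum_{\lambda\in\Lambda}|\widehat{u_g}(\lambda)|^4\geq h(u_g)^4.
\end{equation}

\begin{lem}\label{continuous}
Let $K<G$ be a subgroup. Assume that $h(u_g)\geq c>0$ for all $g$ in a neighborhood $V_0$ of $e$ in $K$. Then there is a nonzero $\eta\in q_1(\widetilde N)_1q_2$ such that $\|\Pi(g)\eta-\eta\|_2\rightarrow0$ as $g\rightarrow e$ in $K$.
\end{lem}

\begin{proof}
For a neighborhood $V\subset V_0$ of $e$ in $K$, let $\cC_V\subset q_1(\widetilde N)_1q_2$ be the $\|\cdot\|_2$-closed convex hull of $\Pi(V)\xi$. Let $\eta_V$ be its element of minimal norm, so that
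\begin{equation}\label{minimal}
\|\zeta-\eta_V\|_2^2\leq\|\zeta\|_2^2-\|\eta_V\|_2^2,\quad\text{for every }\zeta\in\cC_V.
\end{equation}
As $V$ shrinks, $\|\eta_V\|_2$ increases to a limit $s\leq1$. By \eqref{minimal}, the net $(\eta_V)$ is Cauchy. Its limit $\eta$ has $\|\eta\|_2=s$ and belongs to every $\cC_V$. By \eqref{fourth}, $\tau(\eta)\geq c^4$, so $\eta\neq0$.

Let $W$ be a neighborhood of $e$ with $W^2\subset V$, and let $g\in W$. Then $\Pi(g)\eta\in\Pi(g)\cC_W\subset\cC_V$. Applying \eqref{minimal} to $\eta$ and to $\Pi(g)\eta$ gives $\|\Pi(g)\eta-\eta\|_2\leq2(s^2-\|\eta_V\|_2^2)^{1/2}$. The right hand side tends to $0$ as $V$ shrinks.
\end{proof}

To get from $\Pi$ back to the defect, we use a tensor analogue of the latter. For a bounded subset $\cX$ of a Hilbert space tensor product $\mathcal H\otimes\mathcal H'$, put
\[\dt(\cX)=\inf_{n\geq1}\ \sup_{\zeta\in\cX}\ \dist(\zeta,\mathcal T_n),\]
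where $\mathcal T_n$ is the set of sums of $n$ elementary tensors. This quantity is subadditive under sums and vanishes on single vectors. It does not increase if we apply to each $\zeta\in\cX$ an operator $T\otimes T'$, where $T,T'$ are contractions which may depend on $\zeta$. We always decompose $L^2(\widetilde N)$ as $L^2(N)\otimes L^2(N\ovt N)$, separating the first leg from the other two.

\begin{lem}\label{transfer}
For every nonzero $\eta\in q_1\widetilde Nq_2$, there is a nonzero $x\in pN$ such that
\[\df(Yx)\leq\dt(\Pi(Y)\eta),\quad\text{for every }Y\subset G.\]
\end{lem}

\begin{proof}
Choose $v=v_{\lambda_1}\otimes v_{\lambda_2}\otimes v_{\lambda_3}$ with $\tau(\eta v^*)\neq0$. Put
\[\zeta=(\id\otimes\id\otimes\tau)(\eta v^*)\in N\ovt N,\qquad x=\Delta^{-1}(E_{\Delta(N)}(\zeta))\in N.\]
Then $\tau(x)=\tau(\eta v^*)\neq0$. Also $px=x$, because $\Delta(p)\zeta=\zeta$. For $g\in G$ we have
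\[\Delta(u_g)\zeta=(\id\otimes\id\otimes\tau)\Big((1\otimes1\otimes u_g^*)\,(\Pi(g)\eta)\,(u_g\otimes\Delta(u_g))\,v^*\Big).\]
Thus $\Delta(u_g)\zeta$ is the image of $\Pi(g)\eta$ under the tensor product of a contraction on $L^2(N)$ and a contraction $L^2(N\ovt N)\rightarrow L^2(N)$. It follows that
\begin{equation}\label{slice}
\dt(\{\Delta(u_g)\zeta\mid g\in Y\})\leq\dt(\Pi(Y)\eta).
\end{equation}

Let $D:\ell^2\Lambda\otimes\ell^2\Lambda\rightarrow\ell^2\Lambda$ be the adjoint of the isometry $\Delta$. It is a contraction which sends $\Delta(u_g)\zeta$ to $u_gx$, and sends an elementary tensor to the pointwise product of its two factors. For $\zeta'\in\mathcal T_n$, the Schmidt decomposition and the Cauchy--Schwarz inequality give $\|D\zeta'\|_{\ell^1}\leq\sqrt n\,\|\zeta'\|_2$. A vector of $\ell^1$-norm at most $C$ is at $\ell^2$-distance at most $C/\sqrt k$ from $\cP_k$, for every $k$. Therefore $\df(Yx)$ is at most the left hand side of \eqref{slice}.
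\end{proof}

\begin{cor}\label{improve}
Let $K<G$ be a subgroup such that every $g\in G\setminus\{e\}$ has infinitely many conjugates under the normalizer of $K$. If $e$ has a neighborhood in $K$ of defect less than $\|p\|_2$, then it has neighborhoods in $K$ of arbitrarily small defect.
\end{cor}

\begin{proof}
Let $\cV$ be the family of neighborhoods of $e$ in $K$. Lemma \ref{subadditive}(2) allows us to take $\eta$ as in Lemma \ref{continuous}. Since $\dt(\Pi(V)\eta)\leq\sup_{g\in V}\|\Pi(g)\eta-\eta\|_2$, Lemma \ref{transfer} gives a nonzero $x\in pN$ with $\inf_{V\in\cV}\df(Vx)=0$. Now apply Lemma \ref{zeroone}, with $A$ the normalizer of $K$.
\end{proof}

\section{Main results}\label{results}

\subsection{Main technical result}
We keep the notation of Section \ref{defect}. The next theorem shows that the height only needs to be controlled near the identity. This matters because a group such as $\Diff^\infty(X)$ is not a bounded power of a small neighborhood of the identity.

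\begin{thm}\label{local}
Assume that every non-trivial conjugacy class of $G$ is uncountable. If $h(u_g)$ is bounded away from $0$ on some neighborhood of $e$ in $G$, then $\df(G)=0$.
\end{thm}

\begin{proof}
Let $\eta$ be given by Lemma \ref{continuous}, for $K=G$. Put $\eta_g=\Pi(g)\eta\in(\widetilde N)_1$. Since conjugation is continuous in $G$, for each $g$ we have $\|\Pi(k)\eta_g-\eta_g\|_2\rightarrow0$ as $k\rightarrow e$. Put $Q=\Delta(p)(N\ovt N)\Delta(p)$. We claim that
\begin{equation}\label{firstleg}
\eta_{g'}^*\eta_g\in p\otimes(Q)_1,\quad\text{for all }g,g'\in G.
\end{equation}

The element $y=\eta_{g'}^*\eta_g$ lies in $q_2\widetilde Nq_2=M\ovt Q$, so we can write $y=\sum_{s\in G}u_s\otimes y_s$, with $y_s\in Q$. As $k\rightarrow e$, we have in $\|\cdot\|_2$ that
\[\sum_{s\in G}u_{ksk^{-1}}\otimes\Delta(u_k)y_s\Delta(u_k)^*=\pi_2(k)y\pi_2(k)^*=(\Pi(k)\eta_{g'})^*(\Pi(k)\eta_g)\longrightarrow y.\]
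Suppose that $y_s\neq0$. Comparing coefficients, we find a neighborhood $U$ of $e$ such that $\|y_{ksk^{-1}}\|_2\geq\|y_s\|_2/2$, for every $k\in U$. The coefficients of $y$ are square summable, so $\{ksk^{-1}\mid k\in U\}$ is finite. Countably many left translates of $U$ cover $G$. Hence the conjugacy class of $s$ is countable, and $s=e$. This proves \eqref{firstleg}.

Next, we show that $\dt(\Pi(G)\eta)=0$. Let $f\in\widetilde N$ be the supremum of the left supports of all $\eta_g$, and let $\varepsilon>0$. We can find a finite set $F\subset G$ and $\kappa>0$ such that $a=\sum_{k\in F}\eta_k\eta_k^*$ and its spectral projection $f'=1_{[\kappa,\infty)}(a)$ satisfy $\|f-f'\|_2<\varepsilon$. Let $c\in\widetilde N$ be such that $ca=f'$. Then for every $g\in G$ we have
\[\|\eta_g-f'\eta_g\|_2<\varepsilon\quad\text{and}\quad f'\eta_g=\sum_{k\in F}(c\eta_k)(\eta_k^*\eta_g).\]
By \eqref{firstleg}, the $k$-th summand is the image of the fixed vector $c\eta_k$ under a tensor product of two contractions. So $\dt(\{f'\eta_g\mid g\in G\})=0$, and therefore $\dt(\Pi(G)\eta)\leq\varepsilon$.

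Lemma \ref{transfer} now gives a nonzero $x\in pN$ with $\df(Gx)=0$. Lemma \ref{zeroone}, applied to $\cV=\{G\}$ and $A=G$, yields $\df(G)=0$.
\end{proof}

\subsection{A superrigidity criterion for Polish groups}
In the following definition, one should think of $H_n$ as the group of transformations supported in the $n$-th of a sequence of disjoint balls, and of $K_n$ as the group supported in a smaller concentric ball.

\begin{defn}\label{localizable}
A non-trivial Polish group $G$ is \emph{localizable} if there exist an integer $m\geq1$, closed subgroups $K_n<H_n<G$ and elements $b_n\in H_n$, such that for every $n\geq1$:
\begin{enumerate}[(L1)]
\item $H_n$ commutes with $H_j$, for every $j\neq n$;
\item the elements of $K_n$ which are products of at most $m$ conjugates of $b_n^{\pm1}$ by elements of $H_n$ form a non-meager subset of $K_n$;
\item some countable family of conjugates of $K_n$ generates an open subgroup of $G$;
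\item every $g\in G\setminus\{e\}$ has infinitely many conjugates under the normalizer of $K_n$.
\end{enumerate}
\end{defn}

By (L4), a localizable group is icc. Recall that $G$ is \emph{Roelcke precompact} if for every neighborhood $U$ of $e$, there is a finite set $F$ with $G=UFU$.

\begin{thm}\label{criterion}
Let $G$ be a localizable Polish group. Assume that every non-trivial conjugacy class of $G$ is uncountable, or that $G$ is Roelcke precompact. Then the discrete group $G$ is W$^*$-superrigid.
\end{thm}

We will use Pettis' theorem in the following form: if $B$ is a non-meager analytic subset of a Polish group, then $B^{-1}B$ is a neighborhood of $e$ \cite[Theorems 9.9 and 21.6]{Ke95}. The sets on which the defect is controlled need not have the Baire property, so we apply Pettis' theorem only to analytic subsets of them.

\begin{proof}
Let $LG=pNp$ be as in Section \ref{defect}. Put $\varepsilon=\|p\|_2/(5m)$ and
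\[S_n=\{g\in G\mid\dist(u_g,\cP_n)\leq\varepsilon\}.\]
Then $\df(S_n)\leq\varepsilon$ and $G=\bigcup_nS_n$. Let $Z_n$ be the centralizer of $H_n$ in $G$, which is a closed subgroup.

\smallskip
{\bf Step 1.} \emph{For some $n$, the set $S_nZ_n$ contains a neighborhood of $e$ in $H_n$.}

Assume the contrary, and fix a complete compatible metric on $G$. We can choose recursively $h_n\in H_n\setminus S_nZ_n$ so close to $e$ that the products $h_1\cdots h_n$ form a Cauchy sequence. Let $g$ be its limit, and take $n$ with $g\in S_n$. By (L1), $h_n^{-1}h_1\cdots h_j\in Z_n$ for all $j\geq n$. Hence $h_n^{-1}g\in Z_n$. This gives $h_n\in gZ_n\subset S_nZ_n$, a contradiction.

We fix this $n$, and an open neighborhood $V$ of $e$ in $H_n$ with $V\subset S_nZ_n$.

\smallskip
{\bf Step 2.} \emph{The identity has neighborhoods in $K_n$ of arbitrarily small defect.}

The set $C=\{ab_na^{-1}\mid a\in V\}$ is analytic. Since $Z_n$ commutes with $b_n$, we have $C\subset S_nb_nS_n^{-1}$, and so $\df(C)\leq2\varepsilon$. Countably many left translates of $V$ cover $H_n$. Thus the $H_n$-conjugacy classes of $b_n$ and $b_n^{-1}$ are countable unions of conjugates of $C$ and $C^{-1}$. It follows that the set in (L2) is a countable union of analytic subsets of $K_n$, each of defect at most $2m\varepsilon$.

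One of these, say $B$, is non-meager in $K_n$. By Pettis' theorem, $B^{-1}B$ is a neighborhood of $e$ in $K_n$, and its defect is at most $4m\varepsilon<\|p\|_2$. Step 2 now follows from (L4) and Corollary \ref{improve}.

\smallskip
{\bf Step 3.} \emph{The identity has neighborhoods in $G$ of arbitrarily small defect.}

By (L3) and Baire's theorem, there are conjugates $K^{(1)},\dots,K^{(k)}$ of $K_n$ such that $K^{(1)}\cdots K^{(k)}$ is non-meager in $G$. Let $\alpha>0$. Step 2 provides an open neighborhood $W$ of $e$ in $K_n$ with $\df(W)\leq\alpha$. Each $K^{(j)}$ is a countable union of sets of the form $aWb$, with $a,b\in G$. Hence some product of $k$ such sets is non-meager in $G$. This product is analytic and has defect at most $k\alpha$. By Pettis' theorem, $e$ has a neighborhood in $G$ of defect at most $2k\alpha$. Since $k$ does not depend on $\alpha$, Step 3 follows.

\smallskip
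We can now conclude that $\df(G)=0$. If the non-trivial conjugacy classes are uncountable, this follows from Step 3, Lemma \ref{subadditive}(2) and Theorem \ref{local}. If $G$ is Roelcke precompact, it follows from Step 3 and the inequality $\df(UFU)\leq2\df(U)$. Lemma \ref{subadditive}(2) and Proposition \ref{height} finish the proof.
\end{proof}

\subsection{Localizable transformation groups}
We write $[f,g]=fgf^{-1}g^{-1}$, and say that a transformation is \emph{supported in} $W$ if it is the identity outside $W$. We will use two classical observations. The first is Higman's double commutator trick \cite{Hi54}.

\begin{lem}\label{tricks}
The following hold.
\begin{enumerate}[\rm(1)]
\item Let $L<H$ be groups and let $b\in H$ be such that $L$ commutes with $bLb^{-1}$. Then every commutator of two elements of $L$ is a product of four conjugates of $b^{\pm1}$ by elements of $H$.
\item Let $g$ be a transformation with $gW\cap W=\emptyset$. Then the map $f\mapsto fgf^{-1}$ is injective on any group of transformations supported in $W$.
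\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $f,f'\in L$. Since $bf^{-1}b^{-1}$ commutes with $L$, we have $[f,f']=[[f,b],f']$. Moreover, $[f,b]$ is a product of two conjugates of $b^{\pm1}$.

(2) If $f$ is supported in $W$ and commutes with $g$, then $f=gfg^{-1}$ is also supported in $gW$. So $f=e$.
\end{proof}

\begin{prop}\label{manifolds}
The groups in parts {\rm(a)} and {\rm(b)} of Theorem \ref{main}, with the $C^r$ and the $C^\infty$ topology respectively, are localizable Polish groups whose non-trivial conjugacy classes are uncountable.
\end{prop}

\begin{proof}
Let $D_s$ be the closed ball of radius $s$ centered at $0$ in $\R^{\dim X}$.

\smallskip
{\bf Case (a).} We rely on the following facts.
\begin{itemize}
\item The group $\Diff^r(X)$ is Polish, and $G^0:=\Diff^r_0(X)$ is an open subgroup which is simple.
\item For an open ball, the group of $C^r$ diffeomorphisms which are isotopic to the identity by a compactly supported isotopy is perfect.
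\end{itemize}
See \cite{Fi60,EK71,Ma71} for $r=0$, and \cite{Ep70,Ma74,Th74} for $r\geq1$. In particular, $G$ is open in $\Diff^r(X)$, hence Polish.

Let $\mathsf K_s$ be the group of $C^r$ diffeomorphisms of $\R^{\dim X}$ which are isotopic to the identity through diffeomorphisms supported in $D_s$. It is open, hence closed, in the Polish group of all $C^r$ diffeomorphisms supported in $D_s$. To see this, use the straight line isotopy if $r\geq1$, and the Alexander trick if $r=0$.

By perfectness, every element of $\mathsf K_1$ is a product of commutators of elements of $\mathsf K_2$. By Baire's theorem there is $j$ such that the elements which are products of at most $j$ such commutators form a non-meager subset of $\mathsf K_1$. Put $\mathsf H=\mathsf K_{10}$, and fix $b\in\mathsf H$ with $bD_2\cap D_2=\emptyset$.

Choose embeddings $\iota_n$ of the interior of $D_{11}$ into $X$ with pairwise disjoint images, smooth if $r\geq1$. Let $K_n$, $H_n$ and $b_n$ be the copies of $\mathsf K_1$, $\mathsf H$ and $b$ in $G^0$ given by $\iota_n$. Then (L1) is clear, and (L2) holds with $m=4j$ by Lemma \ref{tricks}(1).

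To prove (L3), let $K_n'$ be the copy of $\mathsf K_{1/2}$ given by $\iota_n$. As $G^0$ is simple, it is generated by the groups $gK_n'g^{-1}$, $g\in G^0$. Fix a countable dense subset of $G^0$. For every $g\in G^0$, there is $a$ in this subset such that $a^{-1}g$ maps $\iota_n(D_{1/2})$ into $\iota_n(D_1)$. Then $gK_n'g^{-1}\subset aK_na^{-1}$, which proves (L3).

Finally, let $g\in G\setminus\{e\}$. The points moved by $g$ form a non-empty open set, and $\iota_n(\partial D_1)$ is closed and nowhere dense. So there is a small ball $W$ disjoint from $\iota_n(\partial D_1)$ with $gW\cap W=\emptyset$. The time-one maps of isotopies supported in $W$ form an uncountable subgroup of $G^0$. This subgroup normalizes $K_n$, since it either lies in $K_n$ or commutes with it. By Lemma \ref{tricks}(2), $g$ has uncountably many conjugates under the normalizer of $K_n$. This proves (L4) and the assertion about conjugacy classes.

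\smallskip
{\bf Case (b).} The group $G=\Ham(X,\omega)$ is simple \cite{Ba78}. It is closed in the group of symplectomorphisms \cite{On06}, hence Polish.

Let $\omega_0$ be the standard symplectic form, and let $\mathsf H_s$ be the group of time-one maps of time-dependent Hamiltonians supported in $D_s$. A symplectomorphism which is supported in $D_s$ and $C^1$-close to the identity has a generating function supported in $D_s$. So $\mathsf H_s$ is open in the Polish group of symplectomorphisms supported in $D_s$. The Calabi homomorphism assigns to an element of $\mathsf H_s$ the space-time integral of a generating Hamiltonian. It is continuous, and we now let $\mathsf K_s$ be its kernel. By \cite{Ba78}, the kernel of the Calabi homomorphism on the compactly supported Hamiltonian group of an open ball is perfect. Hence every element of $\mathsf K_1$ is again a product of commutators of elements of $\mathsf K_2$.

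Put $\mathsf H=\mathsf H_{10}$, and fix $b\in\mathsf H$ with $bD_2\cap D_2=\emptyset$. By Darboux's theorem and rescaling, we can choose the embeddings $\iota_n$ so that $\iota_n^*\omega=c_n\omega_0$, for constants $c_n>0$. They carry $\mathsf H$ into $G$, and (L1) and (L2) follow as before. The proof of (L3) is unchanged, with $G^0=G$, because symplectomorphisms preserve the integral of a Hamiltonian. For (L4) and the conjugacy classes, use the time-one maps of Hamiltonians supported in $W$. They either commute with $K_n$, or lie in the copy of $\mathsf H_1$, which normalizes $K_n$.
\end{proof}

\begin{prop}\label{measure}
The group $\Aut(X,\mu)$ with the weak topology, and the groups $[\cR]$ in Theorem \ref{main}{\rm(c)} with the uniform topology, are localizable Polish groups whose non-trivial conjugacy classes are uncountable. The Polish group $\Sym(\N)$ is localizable and Roelcke precompact.
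\end{prop}

\begin{proof}
Let $G$ be $\Aut(X,\mu)$ or $[\cR]$. For a measurable set $B$, let $G_B$ be the closed subgroup of elements supported in $B$. By ergodicity, any two disjoint sets of equal measure are exchanged by an involution in $G$ which is supported in their union.

By Ryzhikov's theorem \cite{Ry93}, every measure preserving transformation is a product of at most three involutions from its own full group. So every element of $G_B$ is a product of at most three involutions of $G_B$. Each involution $t\in G_B$ is a commutator in $G_B$. Indeed, splitting the support of $t$ into two $t$-invariant sets of equal measure gives $t=t_1t_2$, where $t_2=ft_1f^{-1}$ for some $f\in G_B$. Then $t=[t_1,f]$.

Choose pairwise disjoint sets $B_1,B_1',B_2,B_2',\dots$ with $\mu(B_n)=\mu(B_n')>0$. Put $K_n=G_{B_n}$ and $H_n=G_{B_n\cup B_n'}$, and let $b_n\in H_n$ exchange $B_n$ and $B_n'$. Then (L1) is clear, and (L2) holds with $m=12$ by Lemma \ref{tricks}(1).

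For (L3), take a finite partition $(P_i)$ of $X$ with $\mu(P_i)\leq\mu(B_n)/2$. Each $G_{P_i\cup P_j}$ lies in a conjugate of $K_n$. Every involution $t$ is the product of its restrictions to the invariant sets $(P_i\cap tP_j)\cup(P_j\cap tP_i)$, $i\leq j$. Hence the groups $G_{P_i\cup P_j}$ generate $G$.

If $g\neq e$, there is a non-null set $W$ with $gW\cap W=\emptyset$ which lies in $B_n$ or in its complement. The uncountable group $G_W$ normalizes $K_n$. Lemma \ref{tricks}(2) gives (L4) and the assertion about conjugacy classes.

Now let $G=\Sym(\N)$. Define $K_n,H_n,b_n$ in the same way, from pairwise disjoint infinite sets $B_n,B_n'$. Every permutation of a countably infinite set is a commutator \cite{Or51}, so (L2) holds with $m=4$. Every permutation is a product of two involutions, so (L3) follows as above from a partition of $\N$ into three infinite sets. For (L4), suppose that $g(x)\neq x$. Let $y\notin\{x,g(x)\}$ range over whichever of $B_n$ and $\N\setminus B_n$ contains $x$. The transposition $(x\,y)$ normalizes $K_n$, and $(x\,y)g(x\,y)$ sends $y$ to $g(x)$. So these conjugates of $g$ are pairwise distinct. Finally, the pointwise stabilizer of a finite set has finitely many double cosets, so $G$ is Roelcke precompact.
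\end{proof}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{maincor}}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{manifolds} and \ref{measure}, each of the listed groups has a Polish topology for which Theorem \ref{criterion} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
By Theorem \ref{main}, isomorphic factors come from isomorphic groups. The abstract group $\Diff^\infty(X)$ determines $X$ up to diffeomorphism \cite{Fi82}, the group $\Homeo(X)$ determines $X$ up to homeomorphism \cite{Wh63}, and $[\cR]$ determines $\cR$ up to isomorphism \cite{Dy63}. This proves (1)--(3), the converse implications being obvious.

For (4), apply Theorem \ref{main} with $\Lambda=G$. It shows that $LG$ is not isomorphic to a proper corner of itself, so $\mathcal F(LG)=\{1\}$. It also shows that every automorphism of $LG$ is, up to an inner one, of the form $u_g\mapsto\chi(g)u_{\delta(g)}$. By Lemma \ref{unique}, such an automorphism is inner only if it is implemented by some $u_k$, that is, only if $\chi=1$ and $\delta$ is inner. The group $\Sym(\N)$ is perfect \cite{Or51} and has no outer automorphisms \cite{SU37}, which gives the last assertion.
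\end{proof}

\section{Further remarks and open problems}\label{remarks}

\subsection{Countable normal subgroups}
Localizability alone does not imply W$^*$-superrigidity. Let $G=\Diff^\infty_0(X)$, and let $\Gamma,\Gamma'$ be non-isomorphic countably infinite amenable icc groups. Then $\Gamma\times G$ is a localizable Polish group, and $L(\Gamma\times G)\cong L(\Gamma'\times G)$ by \cite{Co76}. The two products are not isomorphic, because $\Gamma$ is exactly the set of elements of $\Gamma\times G$ with a countable conjugacy class. Thus the additional hypothesis in Theorem \ref{criterion} cannot be dropped.

\subsection{Amplifications and embeddings}
Theorem \ref{main} describes all groups $\Lambda$ with $L\Lambda\cong(LG)^t$ for some $t\geq1$. We have not treated the case $t<1$ for arbitrary $\Lambda$, nor bimodules of finite index. A more ambitious problem is to describe all embeddings of $LG$ into group factors. For instance, does an embedding of $L(\Diff^\infty_0(X))$ into $L(\Diff^\infty_0(Y))$ force $\dim X\leq\dim Y$? Step 1 in the proof of Theorem \ref{criterion} applies to any homomorphism $G\rightarrow\mathcal U(L\Lambda)$. However, Lemma \ref{zeroone} and Proposition \ref{height} use that the $u_g$ generate a corner of $L\Lambda$.

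\subsection{Other transformation groups}
The restriction $r\neq\dim X+1$ enters only through the simplicity and perfectness theorems quoted in Proposition \ref{manifolds}. Completeness, in contrast, is essential: our argument says nothing about countable groups, and $\Sym(\N)$ has a dense subgroup, the finitary symmetric group, whose factor is hyperfinite. It would be interesting to know whether groups of real analytic diffeomorphisms are W$^*$-superrigid. They have no non-trivial elements of small support, so the construction in Proposition \ref{manifolds} is not available for them.

\end{document}
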